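\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Err}{\mathrm{Err}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Supersolid ground states in dipolar Gross-Pitaevskii theory]{Supersolid ground states in dipolar Gross-Pitaevskii theory with the Lee-Huang-Yang correction}
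\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider the three-dimensional dipolar Gross-Pitaevskii functional with the Lee-Huang-Yang term, at positive density in an infinite slab with Neumann walls. When the dipolar interaction is slightly stronger than the contact repulsion, we prove that the phase diagram has a critical point where a uniform superfluid meets three supersolids. In these three phases the ground state is unique up to symmetries and exactly periodic, with triangular, honeycomb or stripe structure. No particular lattice is imposed on the competitors. We also show, for all values of the parameters, that the density never jumps. As a consequence the expected first-order freezing line lies inside an intermediate phase.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A condensate of strongly magnetic atoms can develop a periodic density modulation while keeping a coherent phase. Such \emph{supersolids} were imagined long ago \cite{Gross,Leggett}. They were produced in 2019 in elongated traps \cite{Tanzi,Boettcher,Chomaz} and later in planar ones \cite{Norcia}, where both triangular and striped patterns have now been seen \cite{Chandra}. These experiments are modelled by the Gross-Pitaevskii functional with the Lee-Huang-Yang (LHY) correction, which in suitable units reads
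\begin{equation}\label{eq:GP}
\mathcal{E}_b(\psi)=\int|\nabla\psi|^2+\frac12\int|\psi|^4+\frac b2\int (K\star|\psi|^2)|\psi|^2+\frac25\int|\psi|^5 .
\end{equation}
We write points as $(x,z)\in\R^2\times\R$, with the dipoles along the $z$ axis, so that
\[
K(x,z)=\frac{3}{4\pi}\frac{|x|^2-2z^2}{(|x|^2+z^2)^{5/2}} .
\]
Convolution with $K$ is the Fourier multiplier $3p^2/(|\xi|^2+p^2)-1$, where $(\xi,p)$ is dual to $(x,z)$. For $b>1$ the total quartic interaction is therefore partly attractive.

Triay \cite{Triay} proved that for $b>1$ the functional \eqref{eq:GP} has minimizers in $\R^3$ above a critical mass; see also Luo and Stylianou \cite{LuoSty}. These are self-bound droplets. Crystals are expected when the gas is confined along the dipoles and has positive density in the other directions. For a harmonic confinement, Zhang, Maucher and Pohl \cite{ZMP} found numerically a critical point, created by the LHY term, where the superfluid meets a triangular and a honeycomb supersolid along first-order lines. The diagram computed by Ripley, Baillie and Blakie \cite{RBB} also contains a stripe phase. These computations compare a few prescribed lattices.

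Showing that a periodic state beats all other states is an instance of the crystallization problem \cite{BlaLew}. For Gross-Pitaevskii models of supersolids, Aftalion, Blanc and Jerrard \cite{ABJ} studied a soft-core interaction in a box. Lewin and Nam \cite{LewNam} proved, for a large class of short-range interactions, that the constant ceases to be a ground state at high density. They list periodicity as an open problem, even in one dimension. Exact ground states are known in other isotropic models: triangular lattices for point particles \cite{Theil,OpenAI,MurSim}, and stripes for perimeter functionals with a nonlocal repulsion \cite{DanRun,Reggiani}. We know of no such result for \eqref{eq:GP}.

We work in a slab with Neumann walls and with $b$ close to $1$. Theorem~\ref{theo:crystal} establishes the critical point and the three supersolid phases, with exact periodicity, uniqueness and a stability estimate that is uniform in the volume. Theorem~\ref{theo:nojump} shows that one feature of the predicted diagram fails in infinite volume: the $|x|^{-3}$ tail of $K$ excludes any jump of the density.

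The idea that a weak pattern is selected by cubic and quartic couplings between waves on a circle comes from Landau's theory of freezing \cite{AleMcT}, and was applied to dipolar gases in \cite{ZMP}. It does not by itself give a global minimizer, because \eqref{eq:GP} is attractive and the small modulations compete with dense droplets. We exclude the latter through an inequality between the kinetic, dipolar and LHY energies which holds in a thick slab for $b$ near $1$. We then write the Landau functional as a sum of squares. This uses the fact, familiar from Zygmund's $L^4$ estimate \cite{Zygmund}, that four unit vectors with zero sum cancel in pairs. Finally, in the spirit of \cite{Theil}, all remaining terms are bounded by the local distance to the crystal.

\section{Main results}

Let $L>0$ be the thickness of the slab $\R^2\times(0,L)$. We call a function \emph{periodic} if it is periodic in $x$ with respect to some lattice of $\R^2$, which may depend on the function. We denote by $\av f$ the mean in $x$ of $\int f\,dz$. For a periodic $\psi$ which is $H^1$ on a period cell, the free energy per unit area at chemical potential $\mu$ is
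\[
\cF(\psi)=\Big\langle|\nabla\psi|^2+\frac12|\psi|^4+\frac b2(K\star|\psi|^2)|\psi|^2+\frac25|\psi|^5-\mu|\psi|^2\Big\rangle .
\]
In the convolution, $|\psi|^2$ is extended by zero outside the slab. No condition is imposed at $z=0,L$, so the walls are of Neumann type. We set
\begin{equation}\label{eq:min}
e(\mu,L)=\inf\{\cF(\psi)\ |\ \psi\text{ periodic}\}.
\end{equation}
The infimum runs over period cells of all shapes and sizes. It is finite since $\widehat K\geq-1$. For $\mu>0$ the uniform superfluid is the constant critical point $\phi>0$ given by
\[
(1+2b)\phi^2+\phi^3=\mu .
\]
To describe the patterns we identify $\R^2$ with $\mathbb C$ and put
\[
h_n(x)=\sum_{\xi^n=1}e^{i\xi\cdot x},\qquad n\in\{2,6\}.
\]
Thus $h_2=2\cos x_1$. The maxima of $h_6$ form a triangular lattice and its minima a honeycomb. Rigid motions always act on $x$ and preserve orientation.

\begin{theo}\label{theo:crystal}
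There is $b_0>1$ such that, for every $1<b<b_0$, there are a point $(\mu_c,L_c)$, smooth local coordinates $(\tau,\gamma)$ of the $(\mu,L)$ plane centered at this point, and constants $\theta_0,\theta_1,\theta_2>0$ with the following property. Fix $\varepsilon_0>0$, and let $(\tau,\gamma)$ be small enough and belong to one of the regions below. Then \eqref{eq:min} has a positive minimizer $\psi_*$, which is unique up to rigid motions and a constant phase.
\begin{itemize}
\item \emph{Superfluid.} If $\tau>(\theta_0+\varepsilon_0)\gamma^2$, then $\psi_*=\phi$.
\item \emph{Triangular and honeycomb supersolids.} If $\gamma\neq0$ and $-\theta_1\gamma^2\leq\tau\leq(\theta_0-\varepsilon_0)\gamma^2$, then for some $k_*>0$ and with $n=6$, the function $\psi_*$ is invariant under the rigid motions preserving $h_n(k_*\cdot)$, and
\begin{equation}\label{eq:shape}
\psi_*(x,z)=\phi\Big(1+a\,m\big(\tfrac{\pi z}L-\tfrac\pi2\big)\,h_n(k_*x)+O(a^2)\Big)
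\end{equation}
uniformly. Here $m>0$ and $-a/\gamma$ lies between two positive constants. The crystal is triangular for $\gamma<0$ and a honeycomb for $\gamma>0$.
\item \emph{Stripe supersolid.} If $\tau<-\theta_2\gamma^2$, the same holds with $n=2$ and $a$ of order $|\tau|^{1/2}$.
\end{itemize}
In each case there is $c>0$ such that every periodic $\psi$, whatever its period, satisfies
\begin{equation}\label{eq:stab}
\cF(\psi)-\cF(\psi_*)\geq c\operatorname*{mean}_{y\in\R^2}d_\psi(y)^2,\qquad d_\psi(y)=\inf_g\big\||\psi|-\psi_*\circ g\big\|_{L^2(B(y,1)\times(0,L))},
\end{equation}
where $g$ runs over rigid motions. Finally, as $b\to1$,
\[
\mu_c\sim\frac{12}{25}(b-1)^2,\qquad L_c\sim\frac{25\sqrt6\,\pi}{4(b-1)^2}.
\]
\end{theo}

Up to normalization, $\tau$ is the bottom of the spectrum of the Hessian at $\phi$, and $\gamma$ is the cubic coupling of the corresponding roton mode. In particular, the gas is already crystalline in a region where the superfluid is linearly stable. Since $\psi_*$ is bounded away from zero, Leggett's superfluid fraction \cite{Leggett}, given by $\inf_\varphi\av{\psi_*^2|\mathbf e+\nabla\varphi|^2}/\av{\psi_*^2}$ with $\varphi$ periodic, is positive for every horizontal unit vector $\mathbf e$. In this sense the crystals are supersolids.

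The estimate \eqref{eq:stab} also describes large finite systems with a mass constraint.

\begin{cor}\label{cor:box}
In the setting of Theorem~\ref{theo:crystal}, let $\psi_R$ minimize \eqref{eq:GP} in the box $(0,R)^2\times(0,L)$, among functions of mass $\av{\psi_*^2}R^2$ vanishing on the lateral faces. Then
\[
\frac1{R^2}\int_{(0,R)^2}d_{\psi_R}(y)^2\,dy=O(R^{-1/2})\qquad\text{as }R\to\infty .
\]
\end{cor}

Our second result concerns the transitions. Recall that $-\partial_\mu e$ is the mass per unit area.

\begin{theo}\label{theo:nojump}
For all $b,L>0$, the function $\mu\mapsto e(\mu,L)$ is $C^1$ on $\R$.

For $1<b<b_0$, the triangular and honeycomb ground states continue as critical points of $\cF$ across a curve $\tau=(\theta_0+O(\gamma))\gamma^2$, on which their free energy equals $\cF(\phi)$. Near every point of this curve with $\gamma\neq0$ small, neither this crystal nor the constant $\phi$ is a ground state.
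\end{theo}

The mechanism behind Theorem~\ref{theo:nojump} is the microemulsion argument of Spivak and Kivelson \cite{SpiKiv}, which was made rigorous for lattice spin systems by Biskup, Chayes and Kivelson \cite{BCK}.

We do not identify the intermediate phase. We also do not treat the region $-\theta_2\gamma^2\leq\tau<-\theta_1\gamma^2$, where hexagons give way to stripes. Extending Theorem~\ref{theo:crystal} to a harmonic trap remains open.

\section{Proof of Theorem~\ref{theo:crystal}}

We have $|\nabla|\psi||\leq|\nabla\psi|$, and when $|\psi|$ is bounded away from zero, equality forces a constant phase. We may therefore assume $\psi\geq0$. No constant below depends on the period lattice.

\subsection{Rescaling and the roton mode}
Let $I=(-\pi/2,\pi/2)$ and write
\[
\psi(x,z)=\phi\,(1+u)\big(\phi^{3/2}x,\tfrac{\pi z}L-\tfrac\pi2\big),\qquad
\delta=\frac{\pi}{L\phi^{3/2}},\quad\kappa=\frac{6b\delta^2}{\phi},\quad\nu=\frac{2(b-1)}\phi-4,
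\]
so that $u\geq-1$. In this section $\av\cdot$ refers to the new variables, and it is the plain mean for functions of $x$ alone. It defines the scalar product $\av{\cdot,\cdot}$ and the norms $\|\cdot\|_p$, with $\|\cdot\|=\|\cdot\|_2$. The scalar product of $L^2(I)$ is $(\cdot,\cdot)$. The operators $\nabla,\Delta$ act on $x$. A family of operators on $L^2(I)$ indexed by $k=|\xi|$ is identified with a Fourier multiplier in $x$.

Let $D_k$ be the compression to $L^2(I)$ of the multiplier $p^2/(k^2+\delta^2p^2)$, that is,
\begin{equation}\label{eq:Dk}
D_kf(z)=\frac1{\delta^{2}}\Big(f(z)-\frac{k}{2\delta}\int_Ie^{-k|z-z'|/\delta}f(z')\,dz'\Big).
\end{equation}
Set $Y_k=\kappa D_k-\nu$, and $H_k=k^2-1-\delta^2\partial_z^2$ with Neumann conditions. Since $\phi$ is a critical point and
\[
\tfrac25\big((1+u)^5-1\big)-2u-u^2=4\big(u+\tfrac{u^2}2\big)^2-u^2+u^4+\tfrac25u^5,
\]
we obtain $\cF(\psi)-\cF(\phi)=\pi^{-1}L\phi^5E(u)$ with
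\begin{equation}\label{eq:E}
E(u)=\av{u,Hu}+\big\langle u+\tfrac{u^2}2,Y\big(u+\tfrac{u^2}2\big)\big\rangle+\big\langle u^4+\tfrac25u^5\big\rangle .
\end{equation}

Fix a smooth function $0\leq\chi\leq1$ supported in $[0.92,1.08]$ and equal to $1$ on $[0.95,1.05]$. Fix also a smooth non-decreasing $\omega$ with $\omega(k)=k-1$ for $k\leq3/2$ and $\omega(k)=1$ for $k\geq3$. The following lemma is proved in Appendix~\ref{app:roton}.

\begin{lem}\label{lem:roton}
For $(\kappa,\nu,\delta)$ close to $(1,1,0)$ with $\delta>0$, there are real numbers $k_0,\tau$ and a positive $L^2$-normalized $m\in C^\infty(\bar I)$, all smooth in the parameters, with the following properties. Put
\[
r=Y_{k_0}m,\qquad\gamma=\int_Irm^2,\qquad\Pi=|m\rangle\langle m|,\qquad\Theta_k=1-\Pi+\omega(k/k_0)\Pi .
\]
\begin{enumerate}
\item[(i)] $(H_{k_0}+Y_{k_0})m=\tau m$, and $k\mapsto(m,(H_k+Y_k)m)$ is stationary at $k_0$.
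\item[(ii)] As $(\kappa,\nu,\delta)\to(1,1,0)$, we have $k_0\to1$, $\tau\to0$, $\|r\|_{L^4}\to0$ and $m\to\sqrt{2/\pi}\cos z$ uniformly, with $m'$ bounded.
\item[(iii)] There is an absolute constant $c_0>0$ such that, for all $k\geq0$, $u\in H^1(I)$ and $f\in L^2(I)$,
\begin{multline}\label{eq:key}
(u,(H_k-\tau)u)+(u+f,Y_k(u+f))-2\chi(k/k_0)\Re\,(u,m)(r,f)\\ \geq c_0\|\Theta_ku\|^2_{L^2(I)}-\tfrac32\|f\|^2_{L^2(I)} .
\end{multline}
\item[(iv)] For fixed $b>1$ close to $1$, there is a point $(\mu_c,L_c)$ where $(\tau,\gamma)$ vanish and form local coordinates, and where $\partial_\mu\tau>0$. At this point $(\kappa,\nu,\delta)\to(1,1,0)$ as $b\to1$.
\end{enumerate}
\end{lem}

The asymptotics of $\mu_c$ and $L_c$ follow from (iv) and the definitions of $\kappa,\nu$. The reason for \eqref{eq:key} is that $Y_k\geq k^{-2}-1$ in the limit, while
\[
(k^2-1)u^2+(k^{-2}-1)(u+f)^2=\big(ku-k^{-1}(u+f)\big)^2-f^2 .
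\]
With $f=u^2/2$, the loss is smaller than the LHY remainder $u^4+\frac25u^5\geq\frac35u^4$.

\subsection{A normal form}
We dilate $x$ so that $k_0=1$, keeping the names of the multipliers. We call a multiplier $A_k$ \emph{admissible} if it is smooth in $k\in[0,\infty)$ and each $(1+k)^j\partial_k^jA_k$ is bounded on $L^p(I)$, uniformly in $k$ and $1\leq p\leq\infty$. We use the same word for matrices of multipliers acting on scalars and on functions of $z$. By \eqref{eq:Dk}, $Y$ is admissible.

An admissible multiplier need not be smooth in $\xi$ at the origin. However, the $\xi$-derivatives of order $j$ of $A_{|\xi|}-A_0$ are $O(|\xi|^{1-j})$. After a smooth cutoff at large $\xi$, its kernel is therefore $O((1+|x|)^{-3})$. In particular, $A$ is bounded in $L^\infty$ on functions with spectrum in a fixed ball.

We decompose
\[
v=\chi(k)(m,u),\qquad w=u-mv=W\Theta u,\qquad W=1-\Pi+\frac{1-\chi}{\omega}\Pi,
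\]
and put $N=N(u)=(v^2,vw,w^2)$. The maps $u\mapsto v$ and $u\mapsto w$ are bounded in every $L^p$. By Lemma~\ref{lem:roton}(i), the multipliers
\[
\sA=\Theta^{-1}(H+Y-\tau)\Theta^{-1},\qquad\sC=\Theta^{-1}\big(Y-\chi|m\rangle\langle r|\big)
\]
extend smoothly across $k=1$, and $\sA-H$ and $\sC$ are admissible. With $\varphi=\Theta u$, \eqref{eq:key} reads
\begin{equation}\label{eq:key2}
(\varphi,\sA_k\varphi)+2\Re(\varphi,\sC_kf)+(f,Y_kf)\geq c_0\|\varphi\|_{L^2(I)}^2-\tfrac32\|f\|_{L^2(I)}^2 .
\end{equation}
By continuity this holds for all $\varphi\in H^1(I)$ at $k=1$ too. Hence $\sA\geq c_0$, and then $\sA\geq c_\delta(1+k^2-\partial_z^2)$. Thus $\sA^{-1}$ maps $L^1(I)$ into $H^1(I)$, and differentiating the inverse shows that it is admissible.

We have $\av{vru^2}=\gamma\av{v^3}+\av{w,rv(u+mv)}$. Therefore
\[
E(u)=\mathcal H(\Theta u,u)+\tau\av{u^2}+\gamma\av{v^3}+\tfrac25\av{u^5},
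\]
where, for independent real fields $\varphi$ and $u$,
\[
\mathcal H(\varphi,u)=\av{\varphi,\sA\varphi}+\av{\varphi,\sC u^2}+\tfrac14\av{u^2,Yu^2}+\av{u^4}+\av{W\varphi,rv(u+mv)} .
\]
By \eqref{eq:key2} and H\"older's inequality, with an absolute constant $C$,
\[
\mathcal H(\varphi,u)\geq c_0\|\varphi\|^2+\tfrac58\|u\|_4^4-C\|r\|_{L^4}\|\varphi\|\,\|u\|_4^2\geq\tfrac12\|u\|_4^4
\]
when $(\kappa,\nu,\delta)$ is close to $(1,1,0)$. Completing the square in $\varphi$, we find admissible multipliers $\sB$ and $\sS=\sS^*$, with $\sA\sB$ admissible, such that
\begin{equation}\label{eq:quartic}
\mathcal H(\varphi,u)=\av{\varphi+\sB N,\sA(\varphi+\sB N)}+\av{N,\sS N},\qquad\av{N(u),\sS N(u)}\geq\tfrac12\|u\|_4^4 .
\end{equation}
The last inequality holds for every real periodic $u\in L^4$.

The scalar entry of $\sS$ which couples $v^2$ to $v^2$ is
\[
s(k)=\int_Im^4+\min_\varphi\Big\{(\varphi,\sA_k\varphi)+(\varphi,\sC_km^2)+\tfrac14(m^2,Y_km^2)+2(W_k\varphi,rm)\Big\}.
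\]
We bound it from below by \eqref{eq:key2}, and from above by taking $\varphi=-\frac12\Theta_km^2$, which corresponds to $u+f=0$ in \eqref{eq:key}. By Lemma~\ref{lem:roton}(ii), uniformly for $0\leq k\leq2$,
\[
\frac58-o(1)\leq\frac{s(k)}{\int_Im^4}\leq\frac{3+k^2}4+o(1).
\]
We now fix $b$ close enough to $1$, and let constants depend on it. Let $\mathsf s(\lambda)$ be the value of $s(\sqrt\lambda)$ at the critical point, and define
\[
s_0=\mathsf s(0)+\tfrac12\mathsf s(4),\qquad s_1=\mathsf s(1)+\mathsf s(3)-\tfrac12\mathsf s(4).
\]
Since $\frac54>\frac78$ and $\frac52<\frac{25}8$, the bounds on $s$ give
\begin{equation}\label{eq:s}
\mathsf s(\lambda)+\mathsf s(4-\lambda)-\tfrac12\mathsf s(4)>0\quad\text{on }[0,4],\qquad0<s_1<3s_0 .
\end{equation}
The first two constants in Theorem~\ref{theo:crystal} are
\[
\theta_0=\frac1{4s_1+6s_0},\qquad\theta_1=\frac{3s_0-s_1}{4s_1^2}.
\]

Finally we introduce a small amplitude $a\neq0$ of either sign, and write $u=aU$, $\tau=a^2\hat\tau$, $\gamma=a\hat\gamma$. From now on $v,w,N$ are computed from $U$. For any real $T\in L^2$ with the same periods as $U$,
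\begin{equation}\label{eq:dual}
a^{-4}E(aU)=\cJ(U,T)+a^{-2}\av{X,\sA X},\qquad X=\Theta U+a\sB N-a^2\sA^{-1}T,
\end{equation}
where
\[
\cJ(U,T)=2\av{\Theta U+a\sB N,T}-a^2\av{T,\sA^{-1}T}+\av{N,\sS N}+\hat\tau\av{U^2}+\hat\gamma\av{v^3}+\tfrac25a\av{U^5}.
\]
All multipliers in $\cJ$ are admissible and depend smoothly on $(a,\hat\tau,\hat\gamma)$, including at $a=0$.

\subsection{The Landau functional is a sum of squares}
Let $\mathcal V$ be the set of real periodic functions $v(x)$ with spectrum in $\{0.9\leq|\xi|\leq1.1\}$. For two functionals on $\mathcal V$ we write $P\simeq P'$ if
\begin{equation}\label{eq:null}
P(v)-P'(v)=\av{(\Delta+1)v,\cT(v)},
\end{equation}
where $\cT$ commutes with rigid motions and is a sum of linear, bilinear and trilinear convolution operators with Schwartz kernels.

\begin{lem}\label{lem:four}
Let $Q$ be a real quartic form whose symbol on $\{\xi_1+\dots+\xi_4=0\}$ is smooth, symmetric and rotation invariant. If the symbol vanishes at $(\xi,-\xi,\xi',-\xi')$ for all unit vectors $\xi,\xi'$, then $Q\simeq0$.
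\end{lem}
\begin{proof}
It suffices to write the symbol locally as $\sum_i(|\xi_i|^2-1)Q_i$ with smooth $Q_i$. A partition of unity and an average over rotations then give \eqref{eq:null}. Only points where all $|\xi_i|=1$ need attention.

Use the coordinates $p_j=\xi_1+\xi_{j+1}$, $j=1,2,3$. The four functions $|\xi_i|^2-1$ have the same linear span as
\[
y_1=p_1\cdot p_2,\qquad y_2=p_1\cdot p_3,\qquad y_3=|p_1|^2+|p_2|^2+|p_3|^2-4,\qquad p_2\cdot p_3 .
\]
At a common zero some $p_j$ is nonzero, say $p_1$. Let $\alpha_2,\alpha_3$ be the components of $p_2,p_3$ orthogonal to $p_1$. Then $(\arg p_1,y_1,y_2,y_3,\alpha_2,\alpha_3)$ are local coordinates, and $p_2\cdot p_3=\alpha_2\alpha_3+y_1y_2/|p_1|^2$. On $\{y=0\}$ the symbol vanishes where $\alpha_2\alpha_3=0$, because there $p_2=0$ or $p_3=0$. Its restriction to $\{y=0\}$ is thus a smooth multiple of $\alpha_2\alpha_3$. Taylor's formula in $y$ concludes the proof.
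\end{proof}

The leading part of $\cJ$ is the Landau functional
\[
P(v)=\av{v^2,\mathsf s(-\Delta)v^2}+\gamma_0\av{v^3}+\tau_0\av{v^2}.
\]
We write $h=h_n$ and treat the two patterns together, with the following data:
\[
\begin{array}{llll}
n=6:&\alpha=2,&\varpi(\lambda)=(\lambda-3)(\lambda-4),&0\leq\vartheta<s_0,\\
n=2:&\alpha=0,&\varpi(\lambda)=\lambda-4,&\vartheta=0 .
\end{array}
\]
Then $\varpi(-\Delta)(h^2-\alpha h-n)=0$. We choose
\begin{equation}\label{eq:ref}
\gamma_0=-2\alpha\big(s_1+\tfrac32\vartheta\big),\qquad\tau_0=\alpha^2\big(s_1+\tfrac32\vartheta\big)-2n(s_0-\vartheta).
\end{equation}
For $n=6$, the ratio $\tau_0/\gamma_0^2$ takes every value in $[-\theta_1,\theta_0)$ as $\vartheta$ varies.

For $j\geq0$, let $v_j$ and $v_{-j}$ be the derivatives of $v$ with symbols $\xi^j$ and $\bar\xi^j$. They satisfy $v_{-j}=(-1)^j\bar v_j$. Put
\[
Z=v^2-\alpha v-n,\qquad B_{ij}=v_{i+n}v_j-v_iv_{j+n}\quad(-10\leq i,j\leq10-n).
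\]

\begin{lem}\label{lem:sos}
With the choice \eqref{eq:ref} we have $P-P(h)\simeq\cR$, where
\begin{equation}\label{eq:R}
\cR(v)\geq c\|\varpi(-\Delta)Z\|^2+c\sum_{i,j}\|B_{ij}\|^2 .
\end{equation}
Moreover, for $\beta\in\R$,
\begin{equation}\label{eq:line}
P(\beta h)=n^2(s_0-\vartheta)\big((\beta^2-1)^2-1\big)+n\alpha^2\big(s_1+\tfrac32\vartheta\big)(\beta^2-\beta)^2 .
\end{equation}
If instead $\tau_0>\theta_0\gamma_0^2$, then $P\simeq\cR$ with $\cR(v)\geq c(\|v\|^2+\|v\|_4^4)$.
\end{lem}
\begin{proof}
Let $\xi,\xi'$ be unit vectors and $\lambda=|\xi+\xi'|^2$. At $(\xi,-\xi,\xi',-\xi')$, three times the symmetrized symbol of $\av{v^2,f(-\Delta)v^2}$ equals
\begin{equation}\label{eq:res}
f(0)+f(\lambda)+f(4-\lambda).
\end{equation}
If $B$ is bilinear, with a symmetric symbol of even modulus, the same quantity for $\|B(v,v)\|^2$ is
\[
\Re B(\xi,-\xi)\overline{B(\xi',-\xi')}+|B(\xi,\xi')|^2+|B(\xi,-\xi')|^2 .
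\]
On the circle, the symbol of $B_{ij}$ is $\frac12(\xi^n-\xi'^n)(\xi^i\xi'^j-\xi^j\xi'^i)$. The sum over $i,j$ of its squared modulus is a polynomial $f_1(\lambda)$. It vanishes at $0$ and $4$, and also at $1$ and $3$ if $n=6$.

Next let $0\leq\chi_1\leq1$ be smooth, with $\chi_1(0)=1$ and support close to $0$. Set $f_2=\chi_1^2-\lambda(4-\lambda)/4$. Since $\Re(\xi\overline{\xi'})^2=1-\lambda(4-\lambda)/2$, Lemma~\ref{lem:four} gives
\[
\sum_{i,j}\|B_{ij}\|^2\simeq\av{v^2,f_1(-\Delta)v^2},\qquad\|\chi_1(-\Delta)v_1^2\|^2\simeq\av{v^2,f_2(-\Delta)v^2}.
\]

Put $f=\mathsf s-\vartheta f_2-cf_1-c\varpi^2$. By \eqref{eq:s} and $\vartheta<s_0$, the function $f(\lambda)+f(4-\lambda)-f(4)/2$ is positive on $[0,4]$ if the support of $\chi_1$ and $c>0$ are small enough. Choose a smooth $\chi_2\geq0$ vanishing on $[5/2,\infty)$, with $\chi_2(\lambda)+\chi_2(4-\lambda)=1$, and define
\[
\tilde f(\lambda)=\chi_2(\lambda)\big(f(\lambda)+f(4-\lambda)-\tfrac12f(4)\big)\geq0,\qquad\tilde{\mathsf s}=\tilde f+c\varpi^2 .
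\]
The expression \eqref{eq:res} is the same for $f$ and $\tilde f$. Although $f$ need not be smooth at $\lambda=0$, the difference $f-\tilde f$ is. Lemma~\ref{lem:four} therefore yields
\begin{equation}\label{eq:fold}
\av{v^2,\mathsf s(-\Delta)v^2}\simeq\av{v^2,\tilde{\mathsf s}(-\Delta)v^2}+c\sum_{i,j}\|B_{ij}\|^2+\vartheta\|\chi_1(-\Delta)v_1^2\|^2 .
\end{equation}
We have $\tilde{\mathsf s}(0)=s_0-\vartheta$, and $\tilde{\mathsf s}(1)=s_1+\frac32\vartheta$ if $n=6$.

Let $\cR$ be the right side of \eqref{eq:fold}, with $v^2$ replaced by $Z$ in its first term. Modulo $\simeq$ we may replace $\tilde{\mathsf s}(-\Delta)v$ by $\tilde{\mathsf s}(1)v$. Expanding then gives $\cR\simeq P+n^2\tilde{\mathsf s}(0)$. At $v=\beta h$ the last two terms of \eqref{eq:fold} vanish, and $Z$ equals $n(\beta^2-1)+\alpha(\beta^2-\beta)h$ plus waves annihilated by $\tilde{\mathsf s}$. This proves \eqref{eq:line}, and with it the first claim.

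For the last claim, apply \eqref{eq:fold} with $n=6$ to $\mathsf s-c'$, with $c'>0$ small and $\vartheta$ near its upper limit, so that $\tau_0>\gamma_0^2/(4\tilde{\mathsf s}(1))$. Then complete the square with $v^2+\gamma_0v/(2\tilde{\mathsf s}(1))$ in place of $Z$. What remains besides squares is $c'\av{v^4}$ and a positive multiple of $\av{v^2}$.
\end{proof}

\subsection{Construction of the crystal}
Let $\Gamma$ be the group of rigid motions preserving $h$. A \emph{profile} is a real $\Gamma$-invariant function $f=\sum_Gf_G(z)e^{iG\cdot x}$, possibly independent of $z$, with
\[
|f|_\cS=\sum_G(1+|G|)^{10}\|f_G\|_{L^\infty(I)}<\infty .
\]
Here $G$ runs over the additive group generated by the $n$-th roots of unity, so $|G|\in\{0,1\}$ or $|G|\geq\sqrt3$. Profiles are even in $x$, and their part with $|G|=1$ is $h$ times a function of $z$. They form a Banach algebra $\cS$, on which admissible multipliers act boundedly.

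\begin{lem}\label{lem:ift}
Assume \eqref{eq:ref}, where for $n=6$ we also allow $\vartheta=s_0$. For $(a,\hat\tau,\hat\gamma)$ near $(0,\tau_0,\gamma_0)$, the function
\[
\cS\times\R\times\cS\ni(f,q,T)\mapsto\cJ\big(f(q\,\cdot),T(q\,\cdot)\big)
\]
has a locally unique critical point $(U_*,q,T_*)$, which is $C^1$ in the parameters. It satisfies $U_*=\beta mh+w_*$ with $w_*\perp mh$, where $\beta$ is close to $1$ and $|w_*|_\cS+|q-1|\leq C|a|$.
\end{lem}
\begin{proof}
A dilation replaces each multiplier $A_k$ by $A_{qk}$. By admissibility, the gradient is thus a smooth map of $\cS\times\R\times\cS$ into itself. Take the parameters $(0,\tau_0,\gamma_0)$, and write $f=\beta mh+f^\perp$ and $y=(f^\perp,q-1)$. The variable $T$ then appears only in the term $2\av{\Theta_{qk}f,T}$.

On $\{y=0\}$ we have $\Theta_{qk}f=0$, and the function equals $P(\beta h)$. By \eqref{eq:line}, this has a non-degenerate minimum at $\beta=1$. At that point the derivative of $\Theta_{qk}f$ in $y$ is $(f^\perp,\dot q)\mapsto\Theta f^\perp+\dot q\,mh$. It is an isomorphism onto $\cS$, and its adjoint is an isomorphism too. Hence exactly one $T$ makes the point critical. The Hessian there is invertible, as one sees by solving successively for $y$, $\beta$ and $T$. The implicit function theorem applies.

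Stationarity in $T$ means that $X=0$ in \eqref{eq:dual}. Thus $\Theta_{qk}U_*=O(a)$ in $\cS$, which gives the bounds.
\end{proof}

Replacing $(a,\hat\tau,\hat\gamma,U_*,T_*)$ by $(\beta a,\beta^{-2}\hat\tau,\beta^{-1}\hat\gamma,\beta^{-1}U_*,\beta^{-3}T_*)$, we may assume $\beta=1$. We also dilate $x$ so that the crystal is $U_*$ itself; all multipliers in $\cJ$ are from now on evaluated at $qk$. For every $U$ we still have $v\in\mathcal V$. With $N_*=N(U_*)$ and $\cJ_*=\cJ(U_*,T_*)$,
\begin{equation}\label{eq:crystal}
U_*=mh+w_*,\qquad\Theta U_*+a\sB N_*=a^2\sA^{-1}T_*,\qquad E(aU_*)=a^4\cJ_* .
\end{equation}
The second identity also shows that $U_*$ is locally in $H^1$. We put
\[
\epsilon=|a|^{1/2}+|\hat\tau-\tau_0|+|\hat\gamma-\gamma_0| .
\]
Our goal is to show that $aU_*$ minimizes $E$ when $\vartheta<s_0$ and $\epsilon$ is small. Constants below do not depend on $\epsilon$.

\subsection{Local frames}
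A competitor may resemble the crystal with a position and an orientation that vary in space. We record these by a field of rigid motions.

Let $\mathcal M=\Gamma\backslash SE(2)$ be the compact manifold of the patterns $h\circ g$, with the distance induced by a left-invariant metric. Write $g^t=g(t+\cdot)$ for $t\in\R^2$. A \emph{frame} is a measurable map $y\mapsto g_y\in\mathcal M$, with the same periods as the field under consideration. Its defect is
\[
\cD_0=\sup_{|t|\leq1}\operatorname*{mean}_y\ \dist(g_{y+t},g_y^t)^2 .
\]
The map $g\mapsto g^t$ has Lipschitz constant at most $C(1+|t|)$. Cutting $t$ into steps of length at most one, we get
\begin{equation}\label{eq:chain}
\operatorname*{mean}_y\ \dist(g_{y+t},g_y^t)^2\leq C(1+|t|)^4\cD_0\qquad\text{for all }t .
\end{equation}
Fix a real radial Schwartz function $\zeta$ with integral $1$ and spectrum in $B(0,1/100)$. For a profile $f$ define
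\[
[f](x)=\int_{\R^2}\zeta(t)f(g_{x-t}t)\,dt,
\]
where $z$ is a parameter. If $f$ does not depend on $x$, then $[f]=f$. If $-\Delta f=\lambda f$, the spectrum of $[f]$ lies within $1/100$ of the circle $|\xi|^2=\lambda$.

\begin{lem}\label{lem:frames}
Let $f,f'$ be profiles of norm at most one, let $A$ be admissible, and put $\sigma_0=\av{[h],(\Delta+1)[h]}$. Then
\begin{enumerate}
\item[(a)] the function $y\mapsto[f](y+t)-f(g_yt)$ has $L^2$ norm at most $C(1+|t|)^2\sqrt{\cD_0}$;
\item[(b)] $\av{[f]}=\av f$, and $[ff']-[f][f']$ is $O(\cD_0)$ in $L^1$ and $O(\sqrt{\cD_0})$ in $L^2$;
\item[(c)] $\|A[f]-[Af]\|+\|\Delta[f]-[\Delta f]\|\leq C\sqrt{\cD_0}$;
\item[(d)] $\av{[f'],A[f]}=\av{f',Af}+\ell\,\sigma_0+O(\cD_0)$, where $\ell=O(1)$ does not depend on the frame.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from \eqref{eq:chain} and the decay of $\zeta$. The first claim of (b) holds because $\widehat\zeta(G)=0$ for $G\neq0$. For the second, put $f_t=f(g_{x-t}t)$ and write
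\[
[ff']-[f][f']=\frac12\iint\zeta(t)\zeta(t')(f_t-f_{t'})(f'_t-f'_{t'})\,dt\,dt' .
\]
This is bounded, and it is $O(\cD_0)$ in $L^1$ by \eqref{eq:chain}.

Next we have
\begin{equation}\label{eq:comm}
(\Delta[f]-[\Delta f])(x)=\int\Big(\Delta\zeta(t)\,(f\circ g_{x-t})(t)+2\nabla\zeta(t)\cdot\nabla(f\circ g_{x-t})(t)\Big)dt .
\end{equation}
The integral vanishes if $g_{x-t}$ is replaced by $g_x^{-t}$. It is therefore $O(\sqrt{\cD_0})$ in $L^2$.

For the claims involving $A$ we decompose $f$ according to the value of $|G|$. The part with $G=0$ commutes exactly, so we may assume $-\Delta f=\lambda f$ with $\lambda\geq1$. Then
\begin{equation}\label{eq:shell}
A[f]-[Af]=-A^{(\lambda)}(\Delta[f]-[\Delta f]),\qquad A^{(\lambda)}_k=\frac{A_k-A_{\sqrt\lambda}}{k^2-\lambda}.
\end{equation}
This proves (c), using only that $A$ is Lipschitz in $k$. The multipliers $A^{(\lambda)}$ are bounded and Lipschitz uniformly in $\lambda$, so (c) applies to their adjoints. By (b) and \eqref{eq:shell}, part (d) thus reduces to the identity
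\begin{equation}\label{eq:strain}
\av{[f'],\Delta[f]-[\Delta f]}=\sigma'\av{\nabla f'\cdot\nabla f}+O(\cD_0),
\end{equation}
with $\sigma'$ depending only on the frame. Indeed, taking $f=f'=h$ then shows that $\sigma_0=n\sigma'+O(\cD_0)$.

By \eqref{eq:comm}, the left side of \eqref{eq:strain} is the mean in $y$ and the integral in $z$ of
\[
\iint\zeta(t-t')\,f'\big(g_{y+t'}(t-t')\big)\,\big(\Delta\zeta(t)+2\nabla\zeta(t)\cdot\nabla_t\big)f(g_yt)\,dt\,dt' .
\]
Choose representatives modulo $\Gamma$ such that $g_{y+t'}(t-t')=g_yt+d(t)$, where $d$ is affine and
\[
|d(t)|\leq C(1+|t-t'|)\dist(g_{y+t'},g_y^{t'}).
\]
Expand $f'$ to first order in $d$. The remainder contributes $O(\cD_0)$ by \eqref{eq:chain}. In the other terms, the non-periodic factors have spectrum in $B(0,1/50)$ as functions of $t$. The periodic factors may therefore be replaced by their means.

The term with $\av{f'f}$ vanishes because $\int\Delta\zeta=0$. The means $\av{f'\nabla f}$ and $\av{f\nabla f'}$ vanish by parity. Finally, by symmetry, $\av{\nabla f'\otimes\nabla f}$ equals $\av{\nabla f'\cdot\nabla f}$ times a fixed matrix: $\frac12\mathrm{Id}$ for $n=6$, and $e_1\otimes e_1$ for $n=2$. This proves \eqref{eq:strain}.
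\end{proof}

Given $v\in\mathcal V$ and a frame, we set
\[
\tilde v=v-[h],\qquad\cD=\cD_0+\|\tilde v\|^2+\|\tilde v\|_4^4 .
\]
The squares found in Lemma~\ref{lem:sos} control this quantity.

\begin{lem}\label{lem:rigid}
If $v\in\mathcal V$ and $|v|\leq M$ with $M\geq1$, there is a frame such that
\[
\cD\leq C\big(\cR(v)+M^2\|(\Delta+1)v\|^2\big).
\]
\end{lem}
\begin{proof}
Consider the jet $\mathbf v=(v_j)_{|j|\leq10}$. Every derivative of $v$ of order at most $10$ is a linear function of $\mathbf v$ plus derivatives of $(\Delta+1)v$. Dropping the latter in the derivatives of order at most $6$ of $\varpi(-\Delta)Z$, we obtain a vector $\mathbf Z(\mathbf v)$ of quadratic polynomials. Put $\Phi=|\mathbf Z|+|B|$, where $B=(B_{ij})$. By \eqref{eq:R} and Bernstein's inequalities,
\[
\|\Phi(\mathbf v)\|^2\leq C\cR',\qquad\cR':=\cR(v)+M^2\|(\Delta+1)v\|^2 .
\]
Let $\mathsf d(\mathbf v)$ be the distance from $\mathbf v$ to the set of jets at $0$ of the patterns $h\circ g$. We claim that
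\begin{equation}\label{eq:alg}
\mathsf d+\mathsf d^2\leq C\Phi
\end{equation}
for every vector with the symmetry $v_{-j}=(-1)^j\bar v_j$.

Since $\mathbf Z(0)\neq0$, we may assume $|\mathbf v|\geq c$. The vectors $\mathbf v^-=(v_j)$ and $\mathbf v^+=(v_{j+n})$, indexed by $-10\leq j\leq10-n$, have the same norm, which is at least $|\mathbf v|/\sqrt2$. Lagrange's identity gives
\[
|B|^2=2\big(|\mathbf v^-|^4-|\mathbf v^+\cdot\overline{\mathbf v^-}|^2\big)\geq|\mathbf v^-|^2\min_{\varphi\in\R}|\mathbf v^+-e^{i\varphi}\mathbf v^-|^2 .
\]
For the optimal $\varphi$, let $\mathbf v'$ be the orthogonal projection of $\mathbf v$ onto the solutions of $v'_{j+n}=e^{i\varphi}v'_j$. It has the same symmetry, and $|\mathbf v-\mathbf v'|\leq\min(|\mathbf v|,C|B|/|\mathbf v|)$. Hence
\[
|\mathbf v-\mathbf v'|+|\mathbf v-\mathbf v'|^2+|\mathbf Z(\mathbf v')|\leq C\Phi(\mathbf v).
\]
Now $\mathbf v'$ is the jet of a real wave $\sum_lA_le^{i\xi_l\cdot x}$, where $\xi_l$ are the consecutive $n$-th roots of $e^{i\varphi}$. For this wave,
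\[
\varpi(-\Delta)Z=\varpi(0)\Big(\sum_l|A_l|^2-n\Big)+\alpha\,\varpi(1)\sum_l(A_{l-1}A_{l+1}-A_l)e^{i\xi_l\cdot x}.
\]
All coefficients on the right are $O(\Phi)$, since they are recovered linearly from the derivatives of order at most $6$ at the origin. The first coefficient gives \eqref{eq:alg} if $n=2$ or if $\Phi\geq1$. If $n=6$ and $\Phi\leq1$, the $A_l$ are bounded. Multiplying the other coefficients by $\bar A_l$, we get $|A_l|^2=A_1A_3A_5+O(\Phi)$. Thus $|A_l|=1+O(\Phi)$ and $A_1A_3A_5=1+O(\Phi)$. The exact equalities characterize the patterns $h\circ g$, and \eqref{eq:alg} follows.

Let $g_y$ be a measurable choice of a pattern whose jet at $0$ is closest to $\mathbf v(y)$. The shorter jet $\check{\mathbf v}=(v_j)_{|j|\leq9}$ already embeds $\mathcal M$, because $e^{i\varphi}$ and then the $A_l$ are recovered smoothly from it. So there is a globally Lipschitz map which expresses $\mathbf v$ in terms of $\check{\mathbf v}$ on the patterns, and it does so up to $O(\mathsf d)$ in general. Moreover, $\nabla\check{\mathbf v}$ is linear in $\mathbf v$ up to derivatives of $(\Delta+1)v$. We obtain
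\[
\nabla\check{\mathbf v}=F(\check{\mathbf v})+\mathsf e,\qquad\|\mathsf e\|^2\leq C\cR',
\]
with $F$ globally Lipschitz. The jets of the patterns solve this equation with $\mathsf e=0$. Apply Gr\"onwall's lemma on the segment $[y,y+t]$, with $|t|\leq1$, and average over $y$. Together with the embedding, this gives $\cD_0\leq C\cR'$.

Finally, $|v(y)-h(g_y0)|\leq\mathsf d(\mathbf v(y))$. So \eqref{eq:alg}, Lemma~\ref{lem:frames}(a) and the boundedness of $[h]$ give the bounds on $\tilde v$.
\end{proof}

\subsection{Bounded competitors}
In this subsection $U$ is real and periodic with $|U|\leq M$, where $1\leq M\leq|a|^{-1/2}$, and the frame is arbitrary. We set
\[
\tilde w=w-[w_*],\qquad\Omega=M\big(\|\tilde w\|+\|(\Delta+1)v\|\big),\qquad\Err=\epsilon\cD+\Omega\sqrt\cD+\Omega^2 .
\]

\begin{lem}\label{lem:bounded}
Uniformly in $M$, we have $\cJ(U,[T_*])=\cJ_*+\cR(v)+O(\Err)$.
\end{lem}
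\begin{proof}
Let $\cL$ be the space of expressions
\[
\Lambda=\av{\tilde w,[f_0]}+\ell_1\av{\tilde v,[h]}+\ell_2\av{(\Delta+1)v,[h]},
\]
where the profile $f_0$ and the numbers $\ell_1,\ell_2$ do not depend on $U$, $M$ or the frame. We first prove the lemma up to an element of $\cL$, and then show that this element is zero.

The functions $\tilde v$ and $(\Delta+1)v$ belong to $\mathcal V$. Their scalar products with any $[f]$ therefore only involve the part of $f$ with $|G|=1$, and belong to $\cL$. By Lemma~\ref{lem:frames}(c) we also have $\sigma_0\in\cL+O(\cD)$.

\smallskip
\emph{Step 1: the Landau functional.} Let $\cT$ be the operator in \eqref{eq:null} given by Lemma~\ref{lem:sos}. Expanding in $\tilde v$ and using $|\tilde v|\leq CM$, we get
\[
\|\cT(v)-\cT([h])\|\leq C\big(\|\tilde v\|+M\|\tilde v\|_4^2\big).
\]
Since $\cT$ commutes with rigid motions, Lemma~\ref{lem:frames}(a) gives $\|\cT([h])-[\cT(h)]\|\leq C\sqrt{\cD_0}$. Hence
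\begin{equation}\label{eq:step1}
P(v)-P(h)-\cR(v)\in\cL+O(\Omega\sqrt\cD).
\end{equation}

\emph{Step 2: the other terms.} For a field $F$ built from $U$ and the frame, let $F_*$ be the profile obtained when $U=U_*$ and $g_yt=y+t$. Put $\tilde F=F-[F_*]$. We say that $F$ is \emph{regular} or \emph{small} if, for all profiles $f$, it satisfies the first or the second line of
\[
\begin{array}{lll}
|F_*|_\cS\leq C,&\|\tilde F\|\leq C\sqrt\cD,&\av{\tilde F,[f]}\in\cL+O(|f|_\cS\,\cD),\\[3pt]
|F_*|_\cS\leq C\epsilon,\quad&\|\tilde F\|\leq C(\epsilon\sqrt\cD+\Omega),\quad&\av{\tilde F,[f]}\in\cL+O(|f|_\cS\,\Err).
\end{array}
\]
A regular field multiplied by a number of size $O(\epsilon)$ is small.

The fields $[T_*]$, $v$, $v^2$ are regular, and the fields $(\Delta+1)v$, $w$, $vw$, $w^2$, $aU^3$ are small. To see this, expand each monomial in $\tilde v,\tilde w$ and recall that $|w_*|_\cS\leq C|a|$. The terms of order zero and one are handled by Lemma~\ref{lem:frames}(b). For the quadratic terms we have
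\[
\|\tilde v^2\|_1\leq\cD,\quad\|\tilde v^2\|\leq\sqrt\cD,\quad\|\tilde v\tilde w\|_1+\|\tilde w^2\|_1\leq C\,\Err,\quad\|\tilde v\tilde w\|+\|\tilde w^2\|\leq C\Omega .
\]
The cubic terms in $aU^3$ obey the same bounds with an additional factor $C|a|M\leq C\epsilon$.

Let $F$ be small, $F'$ regular or small, and $A$ admissible. Then
\begin{equation}\label{eq:pair}
\av{F,AF'}-\av{F_*,AF'_*}\in\cL+O(\Err).
\end{equation}
Indeed, $\av{\tilde F,A\tilde F'}=O(\Err)$. In the two mixed terms, Lemma~\ref{lem:frames}(c) moves the multiplier inside the bracket at a cost $O(\Err)$, and the definitions apply. The term $\av{[F_*],A[F'_*]}$ is covered by Lemma~\ref{lem:frames}(d), because $|F_*|_\cS\leq C\epsilon$.

Now
\[
\Theta U=\Theta w+(q-1)mv-qm(1+k)^{-1}(\Delta+1)v,
\]
and $s(qk)-\mathsf s(k^2)$ is $O(a)$ as an admissible multiplier. Writing $a\av{U^5}=\av{aU^3,U^2}$, we see that $\cJ(U,[T_*])-P(v)$ is a finite sum of terms of the form $\av{F,AF'}$ as in \eqref{eq:pair}. With \eqref{eq:step1}, this gives for some $\Lambda\in\cL$
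\begin{equation}\label{eq:withL}
\cJ(U,[T_*])=\cJ_*+\cR(v)+\Lambda+O(\Err).
\end{equation}

\emph{Step 3: $\Lambda$ vanishes.} Take $\varsigma\in\R$ and a profile $f=\beta mh+f^\perp$ with $f^\perp\perp mh$. For small $\eta$, apply \eqref{eq:withL} with a fixed $M$ to
\[
U(x)=(U_*+\eta f)\big((1+\eta\varsigma)x\big),\qquad g_yt=(1+\eta\varsigma)y+t .
\]
Since $\zeta$ is even, $[f']=f'((1+\eta\varsigma)\,\cdot)+O(\eta^2)$ for every profile $f'$. Hence $\Err=O(\eta^2)$. The crystal is a critical point with respect to both the profile and the dilation, so $\cJ(U,[T_*])=\cJ_*+O(\eta^2)$. As $\cR\geq0$, we get $\Lambda\leq O(\eta^2)$ for both signs of $\eta$. On the other hand,
\[
\Lambda=\eta\big(\av{f^\perp,f_0}+n\ell_1\beta-2n\ell_2\varsigma\big)+O(\eta^2).
\]
Thus $\ell_1=\ell_2=0$ and $f_0$ is a multiple of $mh$. For any $U$ and any frame, $(m,\tilde w)$ has no spectrum within $1/100$ of the unit circle. Therefore $\av{\tilde w,[mh]}=0$, and $\Lambda$ vanishes identically.
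\end{proof}

\subsection{Arbitrary competitors}
Let $U$ be periodic and locally $H^1$, with $aU\geq-1$. Let $U_1$ be its truncation at the levels $\pm M$, and put
\[
U_2=U-U_1,\qquad\cB=\|U_2\|_4^4,\qquad J^2=M^2\av{U^2\mathds 1_{|U|>M}} .
\]
Fix $M_0\geq1$ such that $|[U_*]|\leq M_0/2$ for all frames. Averaging $J^2$ with respect to $dM/M$, we find $M\in[M_0,|a|^{-1/2}]$ such that
\begin{equation}\label{eq:level}
J^2\leq\frac C{|\log|a||}\av{U^4\mathds 1_{|U|>M_0}} .
\end{equation}
The quantities $v,w,\cD,\Omega$ now refer to $U_1$, with the frame given by Lemma~\ref{lem:rigid}. Thus
\begin{equation}\label{eq:DR}
\cD\leq C\big(\cR(v)+\Omega^2\big).
\end{equation}
We apply \eqref{eq:dual} to the full field $U$ with $T=[T_*]$, and set
\[
\Sigma^2=a^{-2}\|X\|^2+\cD+\cB,\qquad\varrho=J+\Omega+\epsilon\sqrt\cD .
\]

\emph{The cost of the truncation.} We compare $\cJ(U,[T_*])$ with $\cJ(U_1,[T_*])$. We have $M\|U_2\|\leq J$ and $M^3\|U_2\|_1\leq J^2$. Hence $N'=N(U)-N(U_1)$ satisfies
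\[
\|N'-N(U_2)\|\leq CJ,\qquad\|N(U_2)\|\leq C\sqrt\cB,\qquad M^2\|N'\|_1\leq CJ^2 .
\]
Applying \eqref{eq:quartic} to $U_2$ gives
\[
\av{N',\sS N'}\geq\tfrac12\cB-CJ(J+\sqrt\cB).
\]
For the cross term, $v^2$ has bounded spectrum and so $|\sS(v^2,0,0)|\leq CM^2$. The fields $vw$ and $w^2$ are small. By Lemma~\ref{lem:frames}(c), $\sS(0,vw,w^2)$ is thus a bounded function plus $O(\varrho)$ in $L^2$. Therefore
\[
|\av{\sS N(U_1),N'}|\leq C\varrho(\varrho+\Sigma).
\]
Similarly, $\Theta[T_*]$ and $\sB^*[T_*]$ are bounded up to $O(\sqrt\cD)$ in $L^2$. So the terms containing $[T_*]$ change by $O(\varrho(\varrho+\Sigma))$. The quadratic and cubic terms change by
\[
O\big(J^2+M^2\|U_2\|_1+\|U_2\|_3^3\big)=O\big(J^2+J\sqrt\cB\big).
\]
On $\{|U|>M\}$ we use $aU\geq-1$ to write $aU^5\geq-U^4\geq-\frac98U_2^4-CM^4$, while $|aU_1^5|\leq M^4$. The quintic term thus decreases by at most $\frac9{20}\cB+CJ^2$. Together with Lemma~\ref{lem:bounded} and $\sA\geq c_0$, this proves
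\begin{equation}\label{eq:almost}
a^{-4}E(aU)-\cJ_*\geq c_0a^{-2}\|X\|^2+\cR(v)+\tfrac1{20}\cB-C\varrho(\varrho+\Sigma).
\end{equation}

\emph{The error $\varrho$ is negligible.} By \eqref{eq:crystal}, the field $\Xi=\Theta U_1-[\Theta U_*]$ equals
\[
\Xi=X-\Theta U_2-a\big(\sB N(U)-[\sB N_*]\big)+a^2\big(\sA^{-1}[T_*]-[\sA^{-1}T_*]\big).
\]
Hence $M\|\Xi\|\leq CJ+C|a|^{1/2}(\Sigma+\Omega)$. We apply $W$ and $\chi(qk)(m,\cdot)$ to $\Xi$. Lemma~\ref{lem:frames}(c) and $|\Theta U_*|_\cS\leq C|a|$ give
\[
\|\tilde w\|+\|(qk-1)v-(q-1)[h]\|\leq C\|\Xi\|+C|a|\sqrt\cD .
\]
The second field is $q(k-1)v+(q-1)\tilde v$, and $|q-1|\leq C|a|$. It follows that
\[
\Omega\leq CJ+C|a|^{1/2}\Sigma .
\]
On $\{|U|>M_0\}$ we have $|U|\leq2|U-[U_*]|$. Moreover $U-[U_*]=m\tilde v+\tilde w+U_2$ and $\|\tilde w\|_4^4\leq C\Omega^2$. So \eqref{eq:level} yields
\[
J^2\leq\frac{C}{|\log|a||}\big(\Sigma^2+\Omega^2\big).
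\]
The last two estimates show that $\varrho=o(1)\Sigma$ as $\epsilon\to0$, uniformly in $U$. Inserting this and \eqref{eq:DR} in \eqref{eq:almost}, we conclude that for small $\epsilon$
\begin{equation}\label{eq:final}
E(aU)-E(aU_*)\geq c\,a^4\Sigma^2 .
\end{equation}

\subsection{Conclusion}
We have $\|U-[U_*]\|\leq C(\sqrt\cD+\Omega+J)\leq C\Sigma$. By Lemma~\ref{lem:frames}(a), the function $y\mapsto U(y+t)-U_*(g_yt)$ therefore has $L^2$ norm at most $C(1+|t|)^2\Sigma$. Squaring and integrating over $t$ in a ball, we deduce \eqref{eq:stab} from \eqref{eq:final}. If $aU$ is a minimizer, then $\Sigma=0$. Fixing a typical $y$, we see that $U$ is obtained from $U_*$ by a rigid motion. The expansion \eqref{eq:shape} follows from Lemma~\ref{lem:ift}.

It remains to cover the three regions. In each one we give the value of $a$ to be used in Lemma~\ref{lem:ift} or in \eqref{eq:dual}.

For the hexagonal phases, every number in $[-\theta_1,\theta_0-\varepsilon_0]$ equals $\tau_0/\gamma_0^2$ for some $\vartheta<s_0$. We take $a=\gamma/\gamma_0$, and note that $\gamma_0<0$. The proof applies when $\gamma\neq0$ is small and $\tau/\gamma^2$ is close to $\tau_0/\gamma_0^2$. By compactness, finitely many values of $\vartheta$ suffice.

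For stripes, $\gamma_0=0$ and $\tau_0=-4s_0$. We take $a=\sqrt{\tau/\tau_0}$. Then $\hat\gamma$ is as small as we wish if $\tau<-\theta_2\gamma^2$ with $\theta_2$ large.

For the superfluid we take $a=\sqrt\tau$ and $\tau_0=1$. Then $\hat\gamma$ stays in a compact set on which $\theta_0\hat\gamma^2<1$, and we cover this set by neighborhoods of finitely many values $\gamma_0$. We repeat the last two subsections without frames, with $q=1$, all profiles equal to zero and $\cD=\|v\|^2+\|v\|_4^4$. There are no linear terms, and \eqref{eq:DR} is the last claim of Lemma~\ref{lem:sos}. This ends the proof of Theorem~\ref{theo:crystal}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:box}]
Cut off $\psi_*$ within distance one of the lateral faces, and restore the mass by a factor $1+O(1/R)$. Convolution with $K$ is bounded on $L^2$, and $|K|\leq C|x|^{-3}$. This trial state therefore gives
\[
\mathcal E_b(\psi_R)-\mu\int|\psi_R|^2\leq e(\mu,L)R^2+CR\log R .
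\]
In particular $\int|\psi_R|^4\leq CR^2$. Now repeat $\psi_R$ periodically with period $R+\sqrt R$. The interaction of one copy with all the others is $O(R^{-1/2}\int|\psi_R|^4)=O(R^{3/2})$, and the area of the cell is $R^2+O(R^{3/2})$. The claim follows from \eqref{eq:stab}.
\end{proof}

\section{Proof of Theorem~\ref{theo:nojump}}

\subsection{Continuity of the density}
We return to the original variables. The function $e(\cdot,L)$ is finite and concave, so it suffices to show that it is differentiable. Suppose that its derivative jumps by $2\rho_0>0$ at $\mu$.

Take non-negative periodic functions $\psi_\pm$ which minimize the free energy at $\mu\pm\eta$ up to an error $\eta^2$, and put $\rho_\pm=\psi_\pm^2$. The means $\av{\psi_\pm^5}$ stay bounded as $\eta\to0$. At the chemical potential $\mu$ we have, for small $\eta$,
\[
\cF(\psi_\pm)\leq e(\mu,L)+C\eta,\qquad\av{\rho_+-\rho_-}\geq\rho_0,
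\]
where the second bound follows from concavity. The free energy is continuous under linear deformations of $x$. We may thus assume that both period lattices lie in $\mathbb Q^2$.

We mix the two states in stripes of large integer width $R$. Let $\beta(x_1)$ be continuous, affine on $[0,1]$, zero on $[1,R]$, and such that $\beta(x_1+R)=\pi-\beta(x_1)$. Put $\varsigma=\frac12\cos\beta$, $d=\rho_+-\rho_-$, and
\[
\rho=\cos^2(\beta/2)\rho_++\sin^2(\beta/2)\rho_-=\tfrac12(\rho_++\rho_-)+\varsigma d .
\]
This function is periodic. We average $\cF(\sqrt\rho)$ over the translates of $\beta$. We have
\[
|\nabla\sqrt\rho|^2\leq|\nabla(\cos(\beta/2)\psi_+)|^2+|\nabla(\sin(\beta/2)\psi_-)|^2,
\]
and $\rho\mapsto\rho^{5/2}$ is convex. So the averaged kinetic, LHY and mass terms are at most the mean of those of $\psi_+$ and $\psi_-$, plus $C/R$.

The quartic terms equal $\av{\rho,V\rho}$, where $V(\xi)$ is $\frac{1+2b}2$ minus the operator with kernel $\frac{3b}4|\xi|e^{-|\xi||z-z'|}$ on $L^2(0,L)$. We have $\sum_q|\hat\varsigma_q|^2=\frac14+O(1/R)$ and $\hat\varsigma_0=0$. Hence the averaged quartic terms exceed the mean of those of $\psi_\pm$ by
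\[
\sum_{\xi,q}|\hat\varsigma_q|^2\Big(\hat d_\xi,\big(\tfrac12V(\xi+q)+\tfrac12V(\xi-q)-V(\xi)\big)\hat d_\xi\Big)+O(1/R).
\]
The symbol $V$ is bounded, and $V(\xi)+\frac{3b}4|\xi|\,|1\rangle\langle1|$ has bounded second derivatives in $\xi$. By convexity of $|\xi|$, the second difference above is at most $C|q|^2$. For $\xi=0$ it is at most $C|q|^2-\frac{3b}4|q|\,|1\rangle\langle1|$.

Now $\sum|q|^2|\hat\varsigma_q|^2\leq C/R$. Comparison with a square wave gives $|\hat\varsigma_q|\geq(\pi j)^{-1}-C/R$ at $q=(j\pi/R,0)$ for odd $j>0$. Hence $\sum|q||\hat\varsigma_q|^2\geq cR^{-1}\log R$. Altogether,
\[
e(\mu,L)\leq e(\mu,L)+C\eta+\frac{C-c\rho_0^2\log R}R .
\]
Taking $R$ large and then $\eta$ small gives a contradiction.

\subsection{The intermediate phase}
Apply Lemma~\ref{lem:ift} with $n=6$, $\vartheta=s_0$ and $a=\gamma/\gamma_0$. By \eqref{eq:dual} and symmetry, it produces a critical point $\psi_*$ of $\cF$ for small $\gamma\neq0$ and $\tau/\gamma^2$ in a fixed neighborhood of $\theta_0$. By local uniqueness, this branch continues the ground states of Theorem~\ref{theo:crystal}. Its rescaled energy is
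\[
E_*=a^4\cJ_*(a,\hat\tau),\qquad\hat\tau=\tau/a^2,
\]
where the critical value $\cJ_*$ is $C^1$. At $(0,\tau_0)$ we have $\cJ_*=P(h)=0$ by \eqref{eq:line}, and $\partial_{\hat\tau}\cJ_*=\av{h^2}=6$. Hence $E_*$ vanishes on a curve $\tau=(\theta_0+O(\gamma))\gamma^2$. On this curve, by Lemma~\ref{lem:roton}(iv),
\[
\partial_\mu E_*=a^2\big(6\,\partial_\mu\tau+o(1)\big)\neq0 .
\]
So $\cF(\phi)$ and $\cF(\psi_*)$ are two upper bounds for $e$, which on the curve have the same value and different derivatives in $\mu$. The differentiable function $e(\cdot,L)$ cannot touch both. It is therefore strictly smaller than both on the curve. After rescaling $z$, $e$ is an infimum of continuous functions of $(\mu,L)$, so the strict inequality persists in a neighborhood. \qed

\appendix
\section{Proof of Lemma~\ref{lem:roton}}\label{app:roton}

Here $o(1)$ refers to the limit $(\kappa,\nu,\delta)\to(1,1,0)$. By \eqref{eq:Dk}, for $k>0$ we have $D_kf=\delta^{-2}(f-\Phi)$, where
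\begin{equation}\label{eq:robin}
-\delta^2\Phi''+k^2\Phi=k^2f\quad\text{in }I,\qquad\pm\delta\Phi'+k\Phi=0\quad\text{at }z=\pm\pi/2 .
\end{equation}

\medskip
\paragraph{\textbf{The roton mode}}
For $k$ and $p$ close to $1$, define $y_1,y_2$ and $\tilde p>0$ by
\[
y_1=k^2+\delta^2p^2,\qquad y_2=k^2-\delta^2\tilde p^2=-\frac{\kappa k^2}{\delta^2y_1}.
\]
The quantity $\delta^2\tilde p$ is smooth and positive up to $\delta=0$. Put
\[
f_1=\cos pz,\qquad f_2=\frac{p\sin(p\pi/2)}{\tilde p\sinh(\tilde p\pi/2)}\cosh\tilde pz .
\]
Then $f=f_1+f_2$ satisfies the Neumann conditions, and $\Phi=k^2(f_1/y_1+f_2/y_2)$ solves the differential equation in \eqref{eq:robin}. The boundary conditions in \eqref{eq:robin} are equivalent to
\[
k\cot\frac{p\pi}2=\delta p+\frac{\delta^2y_1^2p}{\kappa k^2}\Big(\delta+\frac k{\tilde p}\coth\frac{\tilde p\pi}2\Big).
\]
This equation is smooth up to $\delta=0$. The implicit function theorem gives a smooth solution $p=1+O(\delta)$. For $\delta>0$ it satisfies $p<1$, so $f>0$.

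By the choice of $y_2$, the number $y_i-1-\nu+\kappa\delta^{-2}(1-k^2/y_i)$ is the same for $i=1,2$. Hence $f$ is an eigenfunction of $H_k+Y_k$, with eigenvalue
\[
\lambda(k)=y_1-1-\nu+\kappa p^2/y_1 .
\]
This is smooth up to $\delta=0$, where it equals $k^2+\kappa k^{-2}-1-\nu$. Let $k_0$ be its non-degenerate minimum near $1$. We set $\tau=\lambda(k_0)$, and let $m$ be the normalized function $f$ at $k=k_0$. Then (i) follows from the Feynman-Hellmann formula. Moreover
\[
r=(\tau+1-k_0^2)m+\delta^2m'',\qquad\|\delta^2m''\|_{L^4}=O(\delta^{1/2}),
\]
and (ii) follows from the explicit form of $m$.

\medskip
\paragraph{\textbf{The critical point}}
For fixed $b$ we may use $(\kappa,\nu)$ as coordinates instead of $(\mu,L)$, and then $\delta^2=\frac{(b-1)\kappa}{3b(\nu+4)}$. An integration by parts gives
\[
\gamma=(\tau+1-k_0^2)\int_Im^3-2\delta^2\int_Im\,m'^2 .
\]
The functions $\delta^{-2}f_2$ and $f_2'$ are bounded, together with their first derivatives in $(\kappa,\nu)$. Therefore, as $b\to1$,
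\[
(\tau,\gamma)\longrightarrow\Big(2\sqrt\kappa-1-\nu,\ \tfrac43(2/\pi)^{3/2}(\sqrt\kappa-\nu)\Big)
\]
in $C^1$ near $(1,1)$. The limit has a non-degenerate zero at $(1,1)$, which persists for $b$ close to $1$. At fixed $L$, $\sqrt\kappa$ is proportional to $\phi^{-2}$ and $\nu+4$ to $\phi^{-1}$. Hence $\phi\,\partial_\phi\tau\to-4+5=1$ at the critical point. This proves (iv).

\medskip
\paragraph{\textbf{Coercivity}}
Put $\eta=u+f$ and consider the quadratic form on $L^2(I)^2$
\[
\mathsf F_k(u,\eta)=(u,(H_k-\tau)u)+(\eta,Y_k\eta)+\tfrac32\|\eta-u\|^2-2\chi(k/k_0)\Re\,(u,m)(r,\eta-u).
\]
We must prove that $\mathsf F_k(u,\eta)\geq c_0\|\Theta_ku\|^2$.

Let $p_j^2$, $j\geq1$, be the eigenvalues of $-\partial_z^2$ with the boundary conditions of \eqref{eq:robin}. They solve $\pi p_j+2\arctan(\delta p_j/k)=j\pi$, so that $k/p_j\leq(k+\delta)/j$. The operator $D_k$ has the same eigenfunctions, with eigenvalues
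\[
d_j=\Big(\delta^2+\frac{k^2}{p_j^2}\Big)^{-1}\geq\Big(\delta^2+\frac{(k+\delta)^2}{j^2}\Big)^{-1}.
\]
This bound also holds at $k=0$, where $D_0=\delta^{-2}$. Dropping $-\delta^2\partial_z^2$ from $H_k$ and using (ii), we get
\[
\mathsf F_k\geq\bigoplus_{j\geq1}\begin{pmatrix}k^2+\frac12&-\frac32\\[2pt]-\frac32&\kappa d_j+\frac12\end{pmatrix}-o(1).
\]
Let $\Lambda_0(k)$ be the lowest eigenvalue of this matrix when $\kappa d_j$ is replaced by $k^{-2}$. The determinant is then $\frac12(k-1/k)^2$. So $\Lambda_0$ is positive except for a non-degenerate zero at $k=1$, and it tends to $\frac12$ at $0$ and at infinity. We obtain $\mathsf F_k\geq\Lambda_0(k)-o(1)$ uniformly in $k$. This proves the claim outside any fixed neighborhood of $k=1$.

Near $k=1$, the same bound shows that the second min-max value of $\mathsf F_k$ exceeds an absolute positive constant. We also have $(\cos,D_k\cos)\leq k^{-2}\|\cos\|^2$, since $\cos\in H^1_0(I)$. Testing with multiples of $\cos z$, we find that the lowest eigenvalue is simple and satisfies $\Lambda(k)=\Lambda_0(k)+o(1)$.

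In this region $\chi=1$, and $\mathsf F_k$ extends holomorphically in $k$. The symbol $p^2/(k^2+\delta^2p^2)$ changes by a relative amount $O(|k-k_0|)$, uniformly in $p$ and $\delta$. Hence, with an absolute constant,
\[
|\mathsf F_k-\mathsf F_{k_0}|\leq C|k-k_0|(\mathsf F_{k_0}+1).
\]
By analytic perturbation theory for forms \cite[Section VII.4]{Kato}, $\Lambda(k)$ and its eigenprojection $Q_k$ are holomorphic and uniformly bounded in a fixed disc around $1$. Vitali's theorem then gives $\Lambda''=\Lambda_0''+o(1)\geq c$ in a fixed real neighborhood of $1$.

Since $Y_{k_0}m=r=-(H_{k_0}-\tau)m$, the vector $(u,\eta)=(m,m)$ is in the kernel of $\mathsf F_{k_0}$. Thus $\Lambda(k_0)=0$, and $\Lambda'(k_0)=0$ by (i). It follows that
\[
\mathsf F_k\geq c(k-k_0)^2+c(1-Q_k).
\]
Because $\|Q_k-Q_{k_0}\|\leq C|k-k_0|$, we may replace $Q_k$ by $Q_{k_0}$ after decreasing $c$. Finally $\|(1-\Pi)u\|\leq\|(1-Q_{k_0})(u,\eta)\|$, and (iii) follows. \qed

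\end{document}
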